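\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{setup}{Setup}
\newtheorem{MainProblem}{Problem}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pgl}{PGL}
\DeclareMathOperator{\psl}{PSL}
\DeclareMathOperator{\agl}{AGL}
\DeclareMathOperator{\asl}{ASL}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fz}{\mathfrak{z}}
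\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title[Recognition via sublinear generic transitivity]{Recognizing primitive groups via a sublinear degree of generic transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the connected definably primitive permutation groups of finite Morley rank that act generically $k$-transitively on a set of rank $n$ with $k\ge Cn^{2/3}$, where $C$ is an absolute constant. They are projective linear groups on Grassmannians and affine groups on tensor products. For large $n$ this gives the sharp bound $n(n+2)$ on the rank of a connected primitive group, and it shows that only $\pgl_{n+1}$, $\agl_n$ and $\asl_n$ have rank above $\binom n2+Cn^{5/3}$. The method also yields a case of the Algebraicity Conjecture with no inductive hypothesis: a simple group that involves $\sym(k)$ and has rank at most $\varepsilon_0k^3$ is algebraic.
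\end{abstract}
\maketitle

\section{Introduction}

Groups of finite Morley rank (fMr) carry an abstract dimension modelled on that of algebraic varieties. The Algebraicity Conjecture of Cherlin and Zilber predicts that the infinite simple ones are algebraic groups over algebraically closed fields. This is a theorem for groups with an infinite elementary abelian $2$-subgroup \cite{ABC08}, and it is open otherwise. Borovik and Cherlin \cite{BC08} showed that general results on permutation groups need not wait for the conjecture: they bounded the rank of a definably primitive group in terms of the rank of the set on which it acts. Their bound goes through the following notion.

\begin{definition}
A permutation group of fMr $(X,G)$ is \emph{generically $k$-transitive} if $G$ has an orbit on $X^k$ whose complement has smaller rank than $X^k$. The largest such $k$ is its \emph{degree of generic transitivity}.
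\end{definition}

If $(X,G)$ is definably primitive, $n=\rk X\ge1$, and $t$ is the degree of generic transitivity, then \cite[Proposition~2.3]{BC08} gives
\begin{equation}\label{eq.BC}
nt\le\rk G\le nt+\tbinom n2 .
\end{equation}
Two problems have guided the subject since. The first asks for the true bound on the rank. It goes back to \cite{BC08} and is conjectured in this form by Berkman and Borovik \cite{BB24}.

\begin{MainProblem}\label{prob.rank}
Let $(X,G)$ be connected and definably primitive with $\rk X=n$. Show that $\rk G\le n(n+2)$, and that $\rk G\ge n^2$ only for the natural actions of $\pgl_{n+1}$, $\agl_n$ and $\asl_n$.
\end{MainProblem}

\begin{MainProblem}\label{prob.gtd}
Classify the primitive groups with a high degree of generic transitivity.
\end{MainProblem}

Work on Problem~\ref{prob.gtd} has concentrated on the extreme case $t\ge n+2$, where $\pgl_{n+1}$ should be the only example \cite[Problem~9]{BC08}. Hrushovski's theorem on strongly minimal sets settles $n=1$. Alt\i nel and Wiscons settled $n=2$ \cite{AW18}, and in \cite{AW17} they treated all $n$ when the action is $2$-transitive and a point stabilizer has a projective quotient. Berkman and Borovik classified the affine groups with $t\ge n+1$ \cite{BB24}. Freitag and Moosa \cite{FM25}, building on Popov \cite{Pop07}, dealt with algebraic actions in characteristic $0$. Karhum\"aki and Ramsey \cite{KR26} removed the restriction on the characteristic and deduced the general statement from the Algebraicity Conjecture.

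The extreme case does not decide Problem~\ref{prob.rank}: with $t\le n+2$, the inequality \eqref{eq.BC} still allows rank about $\frac32n^2$. We solve Problem~\ref{prob.gtd} down to a sublinear threshold.

\begin{MainTheorem}\label{thm.A}
There is an absolute constant $C$ with the following property. Let $(X,G)$ be a connected definably primitive permutation group of fMr with $n=\rk X\ge1$. If it is generically $k$-transitive for some $k\ge Cn^{2/3}$, then one of the following holds for a definable algebraically closed field $F$.
\begin{enumerate}
\item $G=\pgl_N(F)$, and $X$ is the Grassmannian of $s$-dimensional subspaces of $F^N$, where $1\le s\le N/2$.
\item $X=Y\otimes Y'$ for $F$-vector spaces with $\dim Y'\le\dim Y$, and $G=X\rtimes H$ with $\SL(Y)\le H\le\gl(Y)\otimes\gl(Y')$.
\end{enumerate}
\end{MainTheorem}

Both families are needed. For instance, the action in (1) is generically $\lfloor N/s\rfloor$-transitive, so every $s$ occurs.

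\begin{MainCorollary}\label{cor.B}
Let $(X,G)$ be a connected definably primitive permutation group of fMr with $n=\rk X\ge1$. If $\rk G>\binom n2+Cn^{5/3}$, then $(X,G)$ is $\pgl_{n+1}(F)$ on $\mathbb P^n(F)$, or $\agl_n(F)$ or $\asl_n(F)$ on $F^n$, for a field $F$ of rank $1$. In particular, Problem~\ref{prob.rank} has a positive solution for all sufficiently large $n$.
\end{MainCorollary}

The leading term is best possible, since the orthogonal group of a quadric of dimension $n$ has dimension $\binom{n+2}2$. Generic transitivity enters the identification of $G$ only through \eqref{eq.BC} and through the section $\sym(k)$ that it provides. We therefore also obtain the following.

\begin{MainTheorem}\label{thm.C}
There is an absolute constant $\varepsilon_0>0$ such that every infinite simple group of fMr that has $\sym(k)$ as a definable section and has rank at most $\varepsilon_0k^3$ is algebraic.
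\end{MainTheorem}

Nothing is assumed about proper simple sections or centralizers, in contrast with the generic identification theorems for groups of odd type (see \cite{BB26} and its references). We do not compute the constants, so Corollary~\ref{cor.B} says nothing about small $n$. Nor do we reach the conjecture of Borovik and Deloro \cite{BD19} that generic $4$-transitivity already forces a simple group to be algebraic.

As in \cite{AW17}, the central step is to build a projective geometry. Ours is only generic, and its points are involutions. We first find a large symmetric group generated by reflections in the Weyl group. The bound on the rank then forces enough commutation for Desargues' axiom to hold in a Levi subgroup, which produces an algebraic section. We use that section to construct an equivariant vector bundle on $X$, and a finite-dimensional space of sections linearizes the group.

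Several ingredients have older sources. Recognition through reflection groups is the method of the generic identification theorems. Lemma~\ref{lem.generation} is a strong embedding argument, and Lemmas~\ref{lem.ineq} and~\ref{lem.linear} adapt Thompson's order formula, whose rank version is used throughout \cite{ABC08}. Geometries of involutions appear in \cite{BoBu08} and \cite{DW19}, where they serve to eliminate configurations.

\section{Background}

Our references for groups of fMr are \cite{Poi87}, \cite{BN94} and \cite{ABC08}. We work in a saturated model; the conclusions descend to elementary submodels. Generic elements are generic over all parameters named so far. We write $d(A)$ for the definable hull of $A$ and $\sigma(H)$ for the solvable radical of $H$. The \emph{corank} of $K\le H$ is $\rk H-\rk K$. A \emph{$2$-torus} is a finite power of the Pr\"ufer $2$-group $\mu$, and the exponent is its \emph{Pr\"ufer rank}. A group has \emph{odd type} if it has no infinite elementary abelian $2$-subgroup; we allow it to have no involutions.

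\begin{fact}\label{fact.tori}
Let $H$ have odd type.
\begin{enumerate}
\item \cite{BN94,ABC08} The Sylow $2$-subgroups of $H$ are conjugate, they are finite extensions of maximal $2$-tori, and they map onto Sylow $2$-subgroups of definable quotients.
\item \cite{AB08} If $H$ is connected, the centralizer of a $2$-torus is connected and has finite index in the normalizer.
\item \cite{BBC07,BuCh09} If $H$ is connected, every $2$-element lies in a $2$-torus.
\end{enumerate}
\end{fact}

We use the standard consequences freely. Let $H$ be connected of odd type with maximal $2$-torus $T$. The $2$-elements of $C(T)$ lie in $T$, and $N(T)$ controls conjugacy of subsets of $T$. A finite $2$-subgroup that normalizes a connected definable subgroup normalizes one of its maximal $2$-tori. If $K$ is connected, definable and normal, then $T_K=(T\cap K)^\circ$ is a maximal $2$-torus of $K$, and $H=K\,C(T_K)$ by the Frattini argument.

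\begin{fact}[\cite{BN94}]\label{fact.hull}
The hull $d(g)$ is the direct product of a divisible group and a finite cyclic group. If $i,j$ are involutions and $D=d(ij)$, then $i$ inverts $D$, and $iD$ is the union of the $D$-conjugacy classes $iD^2$ and $jD^2$. In particular, $i$ and $j$ are conjugate under $D$ if $D$ is $2$-divisible.
\end{fact}

A connected definable module is \emph{minimal} if it has no proper nontrivial connected definable submodule.

\begin{fact}[Zilber, see {\cite[Chapter~9]{BN94}}]\label{fact.schur}
Let a connected group act on a minimal module $M$, and suppose that a connected abelian normal subgroup $D$ acts nontrivially. Then $D$ generates a definable algebraically closed field of endomorphisms of $M$, over which $M$ is finite-dimensional and the action is linear.
\end{fact}

\begin{fact}[\cite{MP95,BC08}]\label{fact.perm}
Let $G$ be connected, faithful and transitive on $X$. Only the identity fixes a generic subset of $X$ pointwise. If $G$ is definably primitive, its nontrivial definable normal subgroups are transitive. If one of them is abelian, then $G$ is \emph{affine}: $G=V\rtimes H$, where $V$ is regular, is the Fitting subgroup of $G$, and is a faithful irreducible $H$-module, torsion-free or elementary abelian.
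\end{fact}

\begin{fact}\label{fact.alg}\hfill
\begin{enumerate}
\item \cite{ABC08} A connected group with no nontrivial normal $2$-unipotent subgroup is a central product of quasisimple algebraic groups in characteristic $2$ and a connected group of odd type.
\item \cite{ABC08,AC99} A connected definable group of automorphisms of a quasisimple algebraic group consists of inner automorphisms. A perfect central extension of fMr of such a group is algebraic.
\item \cite{LW93,Bor20} A nontrivial irreducible definable module for a quasisimple algebraic group is a finite-dimensional vector space over a definable field, and the action is linear.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact.big}
Let $S$ be a simple algebraic group of Lie rank $r$.
\begin{enumerate}
\item \cite{BGS17} If $K$ is a maximal closed subgroup, then $\dim S\le6\dim S/K$, unless $S$ is classical and $K$ is a \emph{subspace subgroup}. This means the stabilizer of a subspace of the natural module (totally singular, nondegenerate, or a nonsingular $1$-space, if there is a form), or an orthogonal subgroup of a symplectic group in characteristic $2$.
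\item \cite{Lub01} Let $r$ be large. A nontrivial irreducible module has dimension at least $r$. If the dimension is less than $r^2/2$, the image is a classical group on its natural module.
\end{enumerate}
\end{fact}

Definable subgroups of algebraic groups need not be closed. The next lemma collects what is known about them.

\begin{lemma}\label{lem.dense}
Let $H$ be a connected definable Zariski dense subgroup of a simple algebraic group $S$ over a definable field. If $H$ contains a nontrivial unipotent element, or $H'$ contains an involution, then $H=S$.
\end{lemma}
\begin{proof}
A minimal connected definable normal subgroup $K$ of $H$ is dense and simple. In positive characteristic, $K=S$ by \cite[Theorem~1]{Poi01} and the Borel--Tits theorem. In characteristic $0$, a unipotent element of $H$ has its Zariski closure in $H$; the conjugates of this closure generate a closed normal subgroup of $S$.

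So suppose that all elements of $H$ are semisimple. Then $K$ has no involution \cite{BoBu08}. Its Borel subgroups are abelian and conjugate, with generic union \cite[Proposition~2.10]{Mus04}. They therefore contain regular elements and have abelian connected normalizers. By the Frattini argument $H'\le K$.
\end{proof}

\begin{corollary}\label{cor.lin}
Let $H\le\gl(Y)$ be connected, definable and perfect.
\begin{enumerate}
\item If $H$ is generated by hulls of $2$-tori, then $H/\sigma(H)$ is a direct product of simple algebraic groups.
\item If $H$ is irreducible and $H/Z(H)$ is simple algebraic of large Lie rank $r$, then the conclusions of Fact~\ref{fact.big}(2) hold for $Y$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma~\ref{lem.dense}, $H$ projects onto each simple quotient of its Zariski closure. This gives (1). In (2) the closure is a central product of groups of Lie rank $r$, and $Y$ is a tensor product of nontrivial modules for them.
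\end{proof}

\section{Weyl groups and generation}

In this section $H$ is connected of odd type, with maximal $2$-torus $T$ and Weyl group $W=N(T)/C(T)$. The finite group $W$ acts faithfully on $\Lambda=\Q_2\otimes\Hom(\mu,T)$. A \emph{reflection} is an element $s$ that fixes a hyperplane pointwise and is not the identity. A \emph{root} of $s$ is a nonzero linear form vanishing on that hyperplane, and $[T,s]$ is its \emph{root torus}.

Put $A_0=T\cap Z(H)$. The group $H/d(A_0)$ has maximal $2$-torus $T/A_0$, with the same Weyl group and the same reflections. For $t\in T$, the connected centralizer of the image of $t$ is the image of $C^\circ(t)$, because $h\mapsto[h,t]$ takes only finitely many values in $d(A_0)$. In particular, no nontrivial element of $T/A_0$ is central.

\begin{lemma}\label{lem.refl}
Every $2$-element of $W$ is a product of reflections.
\end{lemma}
\begin{proof}
Take a counterexample of least rank. We may assume that $A_0=1$. A $2$-element $w$ with a nonzero fixed vector lies in the Weyl group of the proper subgroup $C(C_T(w)^\circ)$, so it is a product of reflections.

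Suppose that $W$ contains a reflection. Given a $2$-element $w$, choose a reflection $s$ in a Sylow $2$-subgroup containing $w$. The cyclotomic polynomials of $2$-power order are irreducible over $\Q_2$, so every $2$-element $v$ has $\det v=(-1)^{\dim[\Lambda,v]}$. Hence $w$ or $ws$ has a nonzero fixed vector, and $w$ is a product of reflections.

Thus $W$ has no reflection. It has an involution, which must be $-1$. Lift it to a $2$-element $g\in N(T)$. The group $E$ generated by the involutions of $T$ centralizes $g$, so it normalizes a maximal $2$-torus $T'$ of $C^\circ(g)$. This torus contains $g$ and is maximal in $H$. If $E$ acts faithfully on $T'$, it is the full diagonal group of signs and contains a reflection. So some involution $z\in E$ centralizes $T'$. Then the proper subgroup $C^\circ(z)$ contains $T$ and $g$, and by minimality its Weyl group contains a reflection. This is a contradiction.
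\end{proof}

\begin{definition}
A subgroup $A\le T$ is \emph{basic} if $A=T\cap Z(C^\circ(A))$ and the Weyl group of $C^\circ(A)$ is transitive on the involutions of $T/A$. We count $T$ itself as basic. A basic subgroup is a \emph{kernel} if $T/A$ has Pr\"ufer rank $1$; in that case transitivity is automatic.
\end{definition}

\begin{lemma}\label{lem.generation}
$H$ is generated by the groups $C^\circ(A)$ with $A$ basic.
\end{lemma}
\begin{proof}
Let $K$ be the subgroup they generate. It contains $C(T)$ and is normalized by $N(T)$. Suppose that $K<H$. Choose $A\le T$ with $C^\circ(A)$ minimal subject to $C^\circ(A)\not\le K$, and enlarge $A$ to $T\cap Z(C^\circ(A))$. Then $A$ is not basic, so $\bar T=T/A$ has Pr\"ufer rank at least $2$.

Work in $\bar H=C^\circ(A)/d(A)$, and let $K_0$ be the image of $(K\cap C^\circ(A))^\circ$. It is a proper subgroup, normalized by $N(\bar T)$, and it contains $C^\circ(t)$ for every involution $t\in\bar T$. Each reflection centralizes a nontrivial subtorus, so it is represented in $K_0$. Put $K_1=N(K_0)=K_0N(\bar T)$. By Lemma~\ref{lem.refl}, $K_1/K_0$ has odd order.

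So every involution $v\in K_1$ is $K_0$-conjugate into $\bar T$, and $C^\circ(v)\le K_0$. Two conjugates of $K_1$ that share an involution therefore share a maximal $2$-torus, and so are equal. Thus each involution lies in exactly one conjugate of $K_1$.

Let $i$ and $j$ be involutions in different conjugates. An involution of $d(ij)$ would normalize both conjugates and hence lie in both. So there is none, and $i$ is conjugate to $j$. It follows that all involutions of $\bar H$ are conjugate. Then $A$ is basic, a contradiction.
\end{proof}

\begin{lemma}\label{lem.ineq}
Let $i,j\in H$ be distinct commuting involutions. Suppose that $d(ix)$ is $2$-divisible for $x$ generic in $i^{C^\circ(ij)}$. Then $ij\in d(jx)$, and for $g$ generic in $C^\circ(j)$ the element $x^g$ has rank at least $\rk i^{C^\circ(j)}+\rk i^{C^\circ(ij)}$ over $i,j$. In particular,
\[\rk i^H\ge\rk i^{C^\circ(j)}+\rk i^{C^\circ(ij)}.\]
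\end{lemma}
\begin{proof}
We have $jx=(ij)(ix)$, with commuting factors. So $d(jx)$ contains $d((ix)^2)=d(ix)$, and hence $ij$. Therefore $i^gj\in d(jx^g)$. A hull has finitely many involutions, so $i^g$ is algebraic over $j$ and $x^g$. Now $\rk(x^g)=\rk(i^g)+\rk(x^g/i^g)\ge\rk(i^g)+\rk(x^g/g)$.
\end{proof}

\begin{lemma}\label{lem.count}
If $W$ has odd order, then there are at most $\rk H$ kernels.
\end{lemma}
\begin{proof}
We first check that, in a connected group with Weyl group of odd order, $d(ix)$ is $2$-divisible for a generic pair $(i,x)$ of conjugate involutions. Sylow $2$-subgroups are tori, so otherwise the $2$-part of $d(ix)$ is generated by an involution $c$. Then $(i,ic)$ is conjugate to $(xc,x)$ under $d(ix)$. It is also conjugate to $(x,xc)$, because $(x,i)$ is generic too and there are finitely many classes of commuting pairs of involutions. So an element of the Weyl group exchanges two involutions, which is absurd.

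Let $t\in T$ be an involution modulo $A_0$. We claim that at most $\rk t^H$ kernels omit $t$. If $T/A_0$ has Pr\"ufer rank $1$, the only candidate is $A_0$, and $\rk t^H\ge1$. Otherwise choose $t'\in T$ such that $\langle t,t'\rangle$ is a four-group modulo $A_0$. A kernel omitting $t$ contains $t'$ or $tt'$, and is then a kernel of $C^\circ(t')$ or of $C^\circ(tt')$. The claim follows by induction on $\rk H$ and Lemma~\ref{lem.ineq}, applied in $H/d(A_0)$.

By induction again, at most $\rk C^\circ(t)$ kernels contain $t$.
\end{proof}

An irreducible reflection group over $\Q_2$ is a Weyl group or the Shephard--Todd group $G_{24}$ \cite{CE74}. Those of \emph{classical type} act by signed permutations on a set of coordinates and contain all the permutations.

\begin{lemma}\label{lem.component}
If $k$ is large and $\sym(k)$ is a definable section of $H$, then the reflection subgroup of $W$ has an irreducible component of classical type with more than $k/16$ coordinates.
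\end{lemma}
\begin{proof}
Let $c\in\sym(k)$ be a cycle of $2$-power length greater than $k/2$, and let $\tau$ transpose two opposite points of the cycle. The $2$-group $\langle c,\tau\rangle$ is a section of a Sylow $2$-subgroup of $H$. So it has an abelian normal subgroup with quotient a section of $W$. An element of order $8$ in $\langle c\rangle$ does not commute with its conjugate by $\tau$, so it lies outside that subgroup. Hence $W$ has a $2$-element of order greater than $k/8$. By Lemma~\ref{lem.refl}, so does some irreducible component.
\end{proof}

The following setup remains in force through Section~\ref{sec.linear}.

\begin{setup}
$G$ is connected of odd type and rank $\rho$, with maximal $2$-torus $T$ and Weyl group $W$. The reflection subgroup of $W$ has an irreducible component $W_1$ of classical type. We fix a set $\Omega$ of $m$ of its coordinates, with $m$ odd, and assume that
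\[\rho\le\varepsilon m^3 .\]
Here $\varepsilon$ is an absolute constant, small enough for the finitely many estimates below; in particular $m$ is large. Implied constants do not depend on $\varepsilon$, and a quantity is \emph{small} if it is $O(\varepsilon m^2)$.

For $a\ne b$ in $\Omega$, let $Z_{ab}$ be the root torus of the transposition $(a\,b)$. For $S\subseteq\Omega$, put
\[T_S=\prod_{a,b\in S}Z_{ab},\qquad T^S=C_T(\sym(S))^\circ .\]
\end{setup}

The restriction to $T_\Omega$ of a character $\lambda$ of $T$ has coordinates $(\lambda_a)_{a\in\Omega}$, well defined up to an additive constant. It vanishes on $T_J$ exactly when it is constant on $J$. Every root of $W$ is constant off two coordinates.

\begin{proposition}\label{prop.support}
Every basic subgroup $A$ of $T$ contains $T_J$ for some $J\subseteq\Omega$ with $|\Omega\setminus J|=O(\log m)$.
\end{proposition}
\begin{proof}
First let $A$ be a kernel, so $A=\ker\lambda$ for a character $\lambda\colon T\to\mu$. Put $q=\lceil\log_2\rho\rceil+2$, and suppose that $\lambda$ is constant on no set of size $m-2q-2$. Choose disjoint transpositions $s_1,\dots,s_q$, each exchanging coordinates on which $\lambda$ differs. Let $\alpha_i$ be the character $t\mapsto t\,s_i(t)^{-1}\in[T,s_i]\cong\mu$.

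Off these $2q$ coordinates, $\lambda$ stays nonconstant after the removal of any two more. So $\lambda,\alpha_1,\dots,\alpha_q$ are independent, and the only roots in their span are the multiples of the $\alpha_i$. Let $A'$ be their common kernel, and choose $t\in T$ with $\lambda(t)=1$ and $\alpha_i(t)=-1$ for all $i$. The Weyl group of $C^\circ(A',t)$ contains no reflection, so it has odd order.

The images of $\lambda$ under $\langle s_1,\dots,s_q\rangle$ are the characters $\lambda-\sum_{i\in I}c_i\alpha_i$, for fixed $c_i\ne0$ and $I\subseteq\{1,\dots,q\}$. They have distinct kernels, all vanish on $A'$, and at least half vanish on $t$. Lemma~\ref{lem.count} gives $2^{q-1}\le\rho$, a contradiction.

Now let $T/A$ have Pr\"ufer rank $r\ge2$, and let $W'$ be the Weyl group of $C^\circ(A)$. We may assume that some $Z_{ab}$ is not contained in $A$. The images of its $W'$-conjugates contain all the involutions of $T/A$, so $W$ has at least $2^r-1$ reflections. Reflections with independent roots give a strictly increasing chain of centralizers of subtori. Hence the reflection subgroup has rank at most $\rho$ and contains $O(\rho^2)$ reflections, and $r=O(\log m)$.

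The group $W'$ fixes $A$ and is irreducible on the space of linear forms vanishing on $A$, which has dimension $r$. It moves the root of $(a\,b)$. So that space is spanned by $r$ forms $\alpha-w\alpha$, with $\alpha$ a root and $w\in W'$. Each of them is constant off four coordinates.
\end{proof}

\section{Defining the geometry}

For $S\subseteq\Omega$ with $|S|\ge7$, the Weyl group of $C(T^S)$ is $\sym(S)$. Indeed, its reflections are the transpositions, so it contains $\sym(S)$ as a normal subgroup of odd index. It is faithful on $[\Lambda,\sym(S)]$, where $\sym(S)$ is absolutely irreducible. Since $\sym(S)$ has only inner automorphisms and $\Q_2$ has no nontrivial roots of unity of odd order, the index is $1$.

As $m$ is odd, the standard representation of $\sym(\Omega)$ is irreducible modulo $2$. Therefore
\[T=T^\Omega\times T_\Omega,\qquad T_\Omega\cong\Bigl\{(t_a)\in\mu^\Omega:\prod t_a=1\Bigr\},\]
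with $\sym(\Omega)$ permuting the coordinates.

\begin{lemma}\label{lem.connected}
In $C(T^\Omega)$, every finite abelian $2$-subgroup is conjugate into $T$ and has connected centralizer.
\end{lemma}
\begin{proof}
The pointwise stabilizer in $\sym(\Omega)$ of a subset $B\subseteq T$ is a Young subgroup. One of its blocks has odd size, so its fixed group in $T$ is divisible. Thus the stabilizer of $B$ centralizes a subtorus containing $B$, and it is represented in $C^\circ(B)$. By the Frattini argument $C(B)$ is connected. Now apply Fact~\ref{fact.tori}(3) to the generators of an abelian $2$-subgroup, one at a time.
\end{proof}

Let $e_a\in T_\Omega$ have entry $1$ at $a$ and $-1$ elsewhere. Put $z_S=\prod_{a\in S}e_a$; the only relation is $z_\Omega=1$. For $U\subseteq\Omega$ with $|U|\le m-2$, let $H(U)$ be the centralizer in $C(T^\Omega)$ of $\{e_c:c\notin U\}$. It is connected, its Weyl group is $\sym(U)$, and $z_U$ is central in it.

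\begin{definition}
A \emph{subspace} of $H(U)$ of dimension $s$ is an $H(U)$-conjugate of $z_S$, where $S\subseteq U$ and $|S|=s$. Those of dimension $1$, $2$ and $3$ are \emph{points}, \emph{lines} and \emph{planes}. We write $z\le z'$, respectively $z\perp z'$, if $(z,z')$ is conjugate to a pair $(z_S,z_{S'})$ with $S\subseteq S'$, respectively $S\cap S'=\emptyset$. Let $P(z)$ be the set of points $x\le z$, and put $z^\perp=zz_U$. Let $\pi(i)$ be the rank of the set of points of $H(U)$ when $|U|=i$.
\end{definition}

By Lemma~\ref{lem.connected}, any finite family of commuting subspaces is simultaneously conjugate to a family of $z_S$. In particular, a product of commuting subspaces is a subspace. The set $P(z)$ is a single orbit of the connected group $C(z)$, so it has degree $1$. Centralizers in this section and the next are taken in $H(U)$.

\begin{lemma}\label{lem.divisible}
Let $z$ be a subspace, $x$ a point commuting with $z$, and $y$ generic in $x^{C(z)}$. Then $d(xy)$ is $2$-divisible.
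\end{lemma}
\begin{proof}
We use the following remark three times.
\begin{quote}
$(*)$ If $x$ inverts an abelian group $B$ and $xB$ consists of points, then $B$ has at most one involution.
\end{quote}
Indeed, given two involutions $\ell,\ell'\in B$, the product $x\ell\ell'$ of the three commuting points $x$, $x\ell$, $x\ell'$ would be a plane.

Suppose that $d(xy)$ is not $2$-divisible. By $(*)$ and Fact~\ref{fact.hull}, its $2$-torsion is finite cyclic, generated by the $2$-part $c\ne1$ of $xy$. Put $K=C(z,c)$. Then $K$ is connected, and $y$ is $K$-conjugate to $xc$.

We claim that $xc\in x^K$. If $c^2=1$, then $x$ and $xc$ are commuting points, both in $z$ or both orthogonal to $z$, and a transposition exchanges them. Otherwise let $T'$ be an $x$-invariant maximal $2$-torus of $K$. It contains $c$, and the torus $[T',x]$ contains $c^2\ne1$. By $(*)$ applied to $\langle c\rangle[T',x]$, we get $c\in[T',x]$, and the claim follows.

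Thus $y\in x^K=x^Kc$. Let $y'$ be generic in $x^K$ over $x,c$. Then $y'c$ has the same type as $y'$, so the $2$-torsion of $d(xy')$ cannot lie inside $\langle c\rangle$: the $2$-parts of $xy'$ and $xy'c$ would be different powers of $c$. By $(*)$ applied to $d(xy')\langle c\rangle$, this $2$-torsion properly contains $\langle c\rangle$. So $c$ is algebraic over $x,y'$, and
\[\rk(y'/x)=\rk(c/x)+\rk x^K\ge\rk(y/x).\]
Hence $y'$ is generic in $x^{C(z)}$. But $d(xy')$ has more $2$-torsion than $d(xy)$, a contradiction.
\end{proof}

So Lemma~\ref{lem.ineq} applies to a point and a subspace orthogonal to it. For a subspace $z$ of dimension $s\ge1$ and a point $y\perp z$, it gives
\begin{equation}\label{eq.super}
\pi(|U|)\ \ge\ \rk P(z^\perp)+\rk P(zy)\ \ge\ \pi(|U|-s)+\pi(s+1).
\end{equation}

\section{Analyzing the geometry}

\begin{lemma}\label{lem.commute}
Let $|U|\le m/2$, and let $z$ be a line or a plane. Then every point of $z$ commutes with every point orthogonal to $z$.
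\end{lemma}
\begin{proof}
Suppose not. We may assume that $z=z_S$ and that $e_b$ acts nontrivially on $P(z)$ for some $b\in U\setminus S$. The same then holds in $H(U')$ for every $U'\supseteq U$. Let $w(i)$ be the rank of $P(z)$ computed in $H(U')$, where $|U'|=i$. The corresponding set for $U'\setminus\{b\}$ is fixed by $e_b$, so it is not generic, by Fact~\ref{fact.perm}. Hence $w(i)>w(i-1)$, and $w(i)\ge i-m/2$ for $m/2\le i\le m-2$.

Apply \eqref{eq.super} to $z_{S\setminus\{a\}}$ and $e_a$, where $a\in S$. It gives $\pi(i)\ge w(i)+\pi(i-2)$. Since $\rk H(U')=\pi(i)+\rk H(U'\setminus\{b\})$, we have $\rho\ge\sum_i\pi(i)$. Summing twice, $\rho$ is at least a fixed positive multiple of $m^3$, contrary to the Setup.
\end{proof}

It follows that $\rk P(z)=\pi(\dim z)$ and $\rk P(z^\perp)=\pi(|U|-\dim z)$ when $\dim z\le3$. Put $p=\pi(2)$. Note that $\pi(1)=0$ and $p\ge1$.

\begin{lemma}\label{lem.linear}
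For $N\le m/2$ we have $\pi(N)=(N-1)p$.
\end{lemma}
\begin{proof}
The lower bound follows from \eqref{eq.super}. Let $|U|=N\ge3$, let $z$ be a line and $x$ a generic point, and put $D=d(zx)$. As $z$ and $x$ are not conjugate, $D$ has an involution $v$. It commutes with $z$ and $x$, it is algebraic over them, and it is a subspace by Fact~\ref{fact.hull}. We use $\pi(N)\le\rk(v/z)+\rk(x/v)$. There are three cases.
\begin{enumerate}
\item[(a)] $v\in D^2$. Then $vx$ is a point and $vz$ is a line. So $v=yy'$ is a line through $x$, with $y\le z$ and $y'\perp z$. Hence $\pi(N)\le\pi(N-2)+2p$.
\item[(b)] $v\notin D^2$, so that $vz$ is a point and $vx$ is a line, and $v$ is a plane containing $z$ and $x$. Hence $\pi(N)\le\pi(N-2)+\pi(3)$.
\item[(c)] $v\notin D^2$, and $v$ is a point of $z$ orthogonal to $x$. Hence $\pi(N)\le p+\pi(N-1)$.
\end{enumerate}
Take $N=4$, and suppose that no involution falls under (a). Then $D=\langle v\rangle\times D^2$, and $v$ is the only involution of $D$. Since $z^\perp x=z_U\cdot zx$, the only involution of $d(z^\perp x)$ is $v^\perp$. But $(z^\perp,x)$ is also a generic pair consisting of a line and a point. So $\dim v=\dim v^\perp=4-\dim v$, which is impossible as $\dim v$ is odd.

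Thus $\pi(4)\le3p$, and \eqref{eq.super} gives $\pi(3)=2p$. Induction on $N$ now covers all three cases.
\end{proof}

From now on fix $U$ with $|U|=\lfloor m/2\rfloor$. Equality holds throughout \eqref{eq.super}. So the points of $H(S)$ form a generic subset of $P(z_S)$. By Fact~\ref{fact.perm}, \emph{Lemma~\ref{lem.commute} holds for subspaces of every dimension}. Consequently $\le$ is a partial order, $z\mapsto z^\perp$ reverses it, and the subspaces below $z_S$ are exactly the subspaces of $H(S)$. What we prove for $H(U)$ therefore holds inside each subspace.

\begin{proposition}[Joins]\label{prop.join}
Let $z\ne z_U$ be a subspace and $x$ a generic point. Then $z$ and $x$ have a least upper bound $z\vee x$. It has the form $zy$, where $y$ is generic in $P(z^\perp)$, and $x$ is generic in $P(zy)$ over $z,y$.
\end{proposition}
\begin{proof}
Take $y$ generic in $P(z^\perp)$ and $x$ generic in $P(zy)$. By Lemma~\ref{lem.ineq} and equality in \eqref{eq.super}, $x$ is a generic point over $z$, and $zy\in d(zx)$. The generic type is unique, so every generic point arises in this way.

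The group $d(yx)$ is $2$-divisible and lies in $d(zx)$, so $y$ is conjugate to $x$ under $d(zx)$. If $z,x\le z'$, then $d(zx)$ centralizes $z'$. Hence $y\le z'$ and $zy\le z'$.
\end{proof}

We record four consequences.

\begin{enumerate}
\item[(G1)] In a subspace of dimension at least $i$, any $i$ independent generic points have a join. It is generic of dimension $i$, and over it they are independent generic points of it. This follows by induction on $i$. The converse holds by uniqueness of generic types.
\item[(G2)] In a plane $\Pi$, the map $z\mapsto\Pi z$ exchanges points and lines and reverses incidence. So two independent generic lines have exactly one common point, which is generic on each of them. Two independent generic lines through a generic point are independent generic lines.
\item[(G3)] If $z$ is a line and $x,y$ are independent generic points, then a point on both $z\vee x$ and $z\vee y$ lies on $z$. Indeed, let $\Sigma=z\vee x\vee y$. Such a point is orthogonal to $\Sigma(z\vee x)$ and $\Sigma(z\vee y)$. These are independent generic points of the line $\Sigma z$, so it is orthogonal to their join $\Sigma z$.
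\item[(G4)] Let $z$ be a line or a plane and $o$ a generic point. Write $z\vee o=zy$ and $o_z=(y\vee o)y$. Then $o_z$ is a generic point of $z$, by equivariance under $C(z)$. A point $x\le z$ is orthogonal to $o$ if and only if it is orthogonal to $o_z$, because $x\perp y$ and either condition says that $x\perp y\vee o$. Put $z_\infty=zo_z$. Its points are the points of $z$ orthogonal to $o$.
\end{enumerate}

\section{Desargues' axiom}

Fix a point $o$; all generic points are now generic over $o$. We regard $o^\perp$ as the hyperplane at infinity. For independent generic points $a,b$, let $\partial(a,b)=(a\vee b)_\infty$. It is the unique point of $a\vee b$ orthogonal to $o$.

\begin{lemma}[Parallelograms]\label{lem.para}
Let $a,b,c$ be independent generic points. There is a unique point $d=\theta(a,b,c)$ on both $c\vee\partial(a,b)$ and $b\vee\partial(a,c)$. The triples $(b,a,d)$ and $(c,d,a)$ are independent generic, and
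\[\theta(b,a,d)=c,\quad\theta(c,d,a)=b,\quad\partial(c,d)=\partial(a,b),\quad\partial(b,d)=\partial(a,c).\]
\end{lemma}
\begin{proof}
Work in, and over, the plane $\Pi=a\vee b\vee c$. The tuple $(a,b,c,\Pi_\infty)$ is generic, of rank $8p$. Put $\beta=\partial(a,b)$ and $\gamma=\partial(a,c)$. By (G2), the lines $\ell_1=a\vee b$, $\ell_2=a\vee c$ and $\Pi_\infty$ are independent generic, with pairwise intersections $a,\beta,\gamma$.

The pairs $(b,\beta)$, $(c,\gamma)$ and $(\beta,\gamma)$ are independent generic on these three lines, so they have them as joins. Thus $(b,c,\beta,\gamma)$ determines the whole tuple and has rank $8p$; it consists of independent generic points of $\Pi$. So $\ell_3=c\vee\beta$ and $\ell_4=b\vee\gamma$ are independent generic lines, and they meet in a unique point $d$.

The lines $\ell_1,\dots,\ell_4$ determine $b,c,\beta,\gamma$ as intersections, so they too are independent generic. The exchanges $\ell_1\leftrightarrow\ell_3$ and $\ell_2\leftrightarrow\ell_4$ therefore preserve the type of the configuration. They fix $\beta,\gamma,\Pi_\infty$, and they send $(a,b,c,d)$ to $(c,d,a,b)$ and $(b,a,d,c)$.

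Finally, $o$ is independent from the configuration over $\Pi$ and $o_\Pi$. So the new triples are generic in $\Pi$ over $o$, and hence independent generic by (G1).
\end{proof}

\begin{proposition}\label{prop.desargues}
Let $a,b,c,e$ be independent generic points, and put $d=\theta(a,b,c)$ and $f=\theta(a,b,e)$. Then $f=\theta(c,d,e)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem.para}, each of the tuples $(a,c,d,e)$, $(a,b,d,f)$ and $(a,d,e,f)$ determines $(a,b,c,e)$. So each is independent generic. Let $\delta=\partial(d,f)$. It lies on the line at infinity of $b\vee d\vee f$. This line is
\[\partial(b,d)\vee\partial(b,f)=\partial(a,c)\vee\partial(a,e),\]
so $\delta\le a\vee c\vee e$.

Also $f\le e\vee\partial(a,b)$ and $\partial(a,b)\le c\vee d$, so $\delta\le d\vee f\le d\vee c\vee e$. By (G3), $\delta\le c\vee e$, that is, $\delta=\partial(c,e)$. Thus $f$ lies on $d\vee\partial(c,e)$ and on $e\vee\partial(c,d)$.
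\end{proof}

\begin{corollary}\label{cor.M}
The group $C_{H(U)}(o)$ acts definably on a connected abelian group $M$ of small rank. The kernel of the action centralizes every point orthogonal to $o$.
\end{corollary}
\begin{proof}
Let $\tau_{ab}$ be the germ of the map $c\mapsto\theta(a,b,c)$ at the generic point. Its inverse is $\tau_{ba}$. Proposition~\ref{prop.desargues} says that $\tau_{ab}=\tau_{cd}$. Hence $\tau_{ab}$ is independent from $a$ and sends $a$ to $b$, so the germs have rank $\pi(|U|)$. Two independent generic germs can thus be written as $\tau_{ab}$ and $\tau_{bc}$, with $a,b,c$ independent generic.

The map $\theta$ is symmetric in its last two arguments. With $f=\tau_{ab}(e)=\tau_{ae}(b)$ we get
\[\tau_{bc}(f)=\tau_{bf}(c)=\tau_{ae}(c)=\tau_{ac}(e),\]
so $\tau_{bc}\tau_{ab}=\tau_{ac}$. Also $\tau_{ab}\tau_{ac}=\tau_{cd}\tau_{ac}=\tau_{ad}$, which is symmetric in $b$ and $c$. By the Weil--Hrushovski theorem \cite[Chapter~5]{Poi87}, the germs are the generic elements of a connected definable abelian group $M$. The construction is equivariant under $C(o)$, which therefore acts definably on $M$.

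Since $\rho\ge\sum_{i\le|U|}\pi(i)=\binom{|U|}2p$, the rank $(|U|-1)p$ of $M$ is small. Finally, $\tau_{ab}\mapsto\partial(a,b)$ is a well defined equivariant map onto the generic points of $P(o^\perp)$. Apply Fact~\ref{fact.perm}.
\end{proof}

\section{Algebraic sections}

Centralizers are again taken in $G$. We may suppose that $o=e_1$ with $1\in U$, and we put $U_0=U\setminus\{1\}$. For $S\subseteq U_0$ with $m/20\le|S|\le m/5$, let $L_S$ be the normal closure of $d(T_S)$ in $C(T^S)$. By the Frattini argument $C(T^S)=L_SC(T)$. So $L_S$ has Weyl group $\sym(S)$, and it is perfect.

\begin{proposition}\label{prop.L}
We have $L_S/\sigma(L_S)\cong\psl_{|S|}(F)$ for a definable algebraically closed field $F$ of characteristic not $2$. If $S\cap S'=\emptyset$, then $L_S$ and $L_{S'}$ commute.
\end{proposition}
\begin{proof}
The products of two points of $z_S$ generate a connected normal subgroup of $C_{H(U)}(z_S)$. It contains $e_ae_b$ for $a,b\in S$. So its maximal $2$-torus in $T$ is normalized but not centralized by $\sym(S)$, and it contains $T_S$. Hence $L_S\le\langle P(z_S)\rangle$. This proves the second statement. It also shows that the kernel of the action of $L_S$ on $M$ is central.

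By Fact~\ref{fact.schur}, $T$ acts on each $T$-minimal section of $M$ through a character. The kernels of these characters form a $\sym(U_0)$-invariant set of size at most $\rk M$. Suppose that one such character is trivial on $T^S$ but not on $T_S$. Its coordinates on $U_0$ can be normalized to vanish off $S$ and to have sum $0$. Its support then has at least $2$ and fewer than $|U_0|/2$ elements. So its kernel has at least $\binom{|U_0|}2$ conjugates, which is more than $\rk M$.

Consequently, on each $C(T^S)$-minimal section of $M$ where $L_S$ acts nontrivially, the central torus $T^S$ acts nontrivially. By Fact~\ref{fact.schur} the action on that section is linear. The subgroup acting trivially on all the sections of a composition series is solvable. By Corollary~\ref{cor.lin}, $L_S/\sigma(L_S)$ is a product of simple algebraic groups. Its maximal $2$-torus is the image of $T_S$, on which the Weyl group $\sym(S)$ is irreducible. So there is one factor, of type $A_{|S|-1}$.
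\end{proof}

We choose the isomorphism so that $T_J$, for $J\subseteq S$, maps onto the diagonal $2$-torus of the block $\SL_J(F)$.

\begin{lemma}\label{lem.large}\hfill
\begin{enumerate}
\item Let $Y$ be a vector space of dimension at least $m/20$ over a definable field of characteristic not $2$. A definable subgroup $K\le\SL(Y)$ of small corank contains $\SL(Y^0)$, acting trivially on a complement, for some subspace $Y^0$ with $\dim Y^0\ge\frac34\dim Y$.
\item A definable subgroup $K\le L_S$ of small corank contains an $L_S$-conjugate of $T_J$ for some $J\subseteq S$ with $|J|\ge\frac34|S|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $K$ is connected. Its Zariski closure has small codimension, so $Y$ has a composition factor $Y_2/Y_1$ of dimension $\dim Y-O(\varepsilon m)$. The image of $K$ in $\pgl(Y_2/Y_1)$ is irreducible and has small corank. It is dense by Fact~\ref{fact.big}(1), and it meets a maximal unipotent subgroup nontrivially. By Lemma~\ref{lem.dense} it is the whole group.

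By comparison of ranks, the normal subgroup $K_0$ acting trivially on $Y_1$ and $Y/Y_2$ induces $\SL(Y_2/Y_1)$. The kernel is unipotent. Choose an involution $z\in K_0$ whose $(-1)$-eigenspace $Y^0$ has dimension at least $\dim(Y_2/Y_1)-1$. The last term of the derived series of $C^\circ_{K_0}(z)$ is $\SL(Y^0)$.

(2) By (1), after conjugation the image of $K$ contains a block $\SL_J(F)$. Let $K_1$ be the connected component of its preimage in $K$. After conjugation by $\sigma(L_S)$, some maximal $2$-torus $T_1$ of $K_1$ satisfies $T_1T^S=T_JT^S$. Its normalizer in $K_1$ centralizes $T^S$ and induces $\sym(J)$ on $T_J$. Hence $T_J=[T_1,N_{K_1}(T_1)]\le K$.
\end{proof}

Fix disjoint sets $R,R'\subseteq U_0$, each of size $2\lfloor m/10\rfloor$, and put $L=L_R$.

\begin{proposition}\label{prop.small}
The centralizer in $L$ of any $G$-conjugate of $Z_{ab}$ has small corank.
\end{proposition}
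\begin{proof}
Put $\nu=\lfloor m/100\rfloor$. For $J\subseteq\Omega$ of size $\nu$, let $\cC_J$ be the $C(T_J)$-conjugacy class of the tori $Z_{ab}$ with $a,b\notin J$.

\emph{Step 1: $\cC_J$ has small rank.} Take root tori $Z_1,\dots,Z_s\le T_J$ on disjoint pairs of coordinates, with $s=\lfloor\nu/2\rfloor$. The rank $c_i$ of the $C(Z_1,\dots,Z_i)$-class of $Z_{ab}$ does not increase with $i$. By symmetry, $c_i$ is the corank of $C(Z_1,\dots,Z_{i+1})$ in $C(Z_1,\dots,Z_i)$ for $i<s$. Hence $\rk\cC_J\le c_s\le\rho/s$.

\emph{Step 2: if $Z\in\cC_J$ centralizes $T_{J'}$, where $J'\cap J=\emptyset$ and $|J'|\ge\nu+2$, then $Z\in\cC_{J''}$ for some $J''\subseteq J'$.} Conjugate $Z$ into $T$ by an element of $C(T_JT_{J'})$. The result is conjugate to $Z_{ab}$ by an element of $W$ that centralizes $T_J$ and so normalizes $W_1$. It is therefore a root torus of $W_1$ supported on two coordinates. Choose $J''$ avoiding them. An element of $W_1$ fixing the coordinates in $J''$ carries it to a torus $Z_{cd}$ with $c,d\notin J''$.

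Let $\cC$ be the union of the $L$-conjugates of the classes $\cC_J$ with $J\subseteq R$.

\emph{Step 3: each $Z\in\cC$ has an $L$-orbit of small rank.} We may assume that $Z\in\cC_J$ with $J\subseteq R$. The group $L_{R'}$ preserves $\cC_J$. By Step~1, Lemma~\ref{lem.large} and Step~2, there are $g\in L_{R'}$ and $J''\subseteq R'$ with $Z^g\in\cC_{J''}$. Now $L$ preserves $\cC_{J''}$ and commutes with $g$.

\emph{Step 4: for $Z'\in\cC$, the hull $d(Z')$ preserves $\cC$.} Let $Z\in\cC$. Conjugating by $L$, we may assume that $Z\in\cC_J$. By Step~3, the centralizer of $Z$ and $Z'$ in $L_{R\setminus J}$ has small corank. After conjugation by $L_{R\setminus J}$, which preserves $\cC_J$, it contains $T_{J'}$ with $J'\subseteq R\setminus J$ and $|J'|\ge\nu+2$. By Step~2, $Z\in\cC_{J''}$ with $J''\subseteq J'$. Since $d(Z')\le C(T_{J''})$, it preserves $\cC_{J''}\subseteq\cC$.

\emph{Step 5: $\cC$ is the whole conjugacy class.} Let $G_1$ be generated by the hulls of the members of the $\cC_J$ with $J\subseteq R$. It preserves $\cC$ and is normalized by $C(T_R)$. If $J^+\subseteq R$ has size $\nu+2$, the normal closure of $d(T_R)$ in $C(T_{J^+})$ lies in $G_1$. By the Frattini argument, $C(T_{J^+})\le G_1C(T_R)$. These centralizers generate $G$, by Lemma~\ref{lem.generation} and Proposition~\ref{prop.support}. So $G=C(T_R)G_1$, and $Z_{ab}^G=Z_{ab}^{G_1}\subseteq\cC$ for $a,b\in R$.
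\end{proof}

The radical of $L$ need not split off, so we cannot yet speak of transvections in $G$. The next lemma provides a substitute. Split $R$ into two halves $S_1,S_2$, and write $L_i=L_{S_i}$.

\begin{lemma}\label{lem.tensor}
There is a definable abelian subgroup $\fa\le L$, normalized by $L_1$ and $L_2$, of the form $Y_1\otimes Y_2$. Here $Y_i$ is a vector space of dimension $|S_i|$ over a definable field of characteristic not $2$, and $L_i$ acts through $\SL(Y_i)$, inducing all of it.
\end{lemma}
\begin{proof}
Let $Z_0$ be the subtorus of $T_R$ of Pr\"ufer rank $1$ whose elements are constant on $S_1$ and on $S_2$. Put $K=C_L(Z_0)$. It contains $L_1$ and $L_2$, which cover the two simple factors of $K/\sigma(K)$. It normalizes the solvable preimage in $L$ of the unipotent block $\Hom(F^{S_1},F^{S_2})$. Inside that preimage, choose a minimal connected definable $K$-invariant subgroup $\fa$ not centralized by $Z_0$.

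Then $\fa=[\fa,Z_0]$. The product $\fz$ of its proper connected definable $K$-invariant subgroups is centralized by $Z_0$, and hence is central in $\fa$. By Fact~\ref{fact.schur}, $\fa/\fz$ is a vector space over the field generated by $d(Z_0)$.

The commutator map on $\fa/\fz$ satisfies $[\xi v,v']=[v,\xi^{-1}v']$ for $\xi\in d(Z_0)$. If it were nonzero, inversion on $d(Z_0)$ would extend to a definable automorphism of order $2$ of the field. This is impossible in fMr, so $\fa$ is abelian. For $\xi\in Z_0$ acting nontrivially, $v\mapsto[v,\xi]$ kills $\fz$ and is surjective by minimality. Hence $\fz=1$.

Let $\lambda$ be an eigencharacter of $T$ on $\fa$. It vanishes on $T^R$ and not on $Z_0$. So its coordinates can be normalized to vanish off $R$, and then they have nonzero sum on each $S_i$. The subgroup $\ker\lambda$ is basic, so by Proposition~\ref{prop.support} most of the coordinates are zero. Thus $\lambda$ is nonconstant on each $S_i$, and both $L_i$ act nontrivially.

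As $K$ is irreducible, $\sigma(K)^\circ$ acts by scalars. The $L_i$ therefore induce commuting quasisimple groups, and $\fa=Y_1\otimes Y_2$ with $Y_i$ irreducible for $L_i$. By Corollary~\ref{cor.lin}, $\dim Y_i\ge|S_i|-1$. Since $\dim Y_1\dim Y_2\le\rho$, both dimensions are small. The same corollary shows that $L_i$ induces $\SL(Y_i)$ in its natural representation.
\end{proof}

\section{Linearization}\label{sec.linear}

Let $D=d(Z_{ab})$, and let $\Gamma$ be the subgroup of $G$ generated by the conjugates of $D$. It is connected, normal and perfect, and it contains $L$. We now write actions on the left, and $F$ denotes the field of Lemma~\ref{lem.tensor}.

\begin{proposition}\label{prop.linear}
Let $G$ act faithfully and definably primitively on $X$, with all $L$-orbits of small rank. Suppose that $G$ is simple or that $\rk X$ is small. Then $\Gamma$ is definably isomorphic to a linear group over $F$.
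\end{proposition}
\begin{proof}
\emph{Step 1: a subspace attached to a subgroup.} Let $K\le L$ be definable of small corank. By Lemma~\ref{lem.large}, $K\cap L_1$ induces $\SL(Y^0)$ on some $Y^0\le Y_1$ with $\dim Y^0\ge\frac34\dim Y_1$. Call the nonzero vectors of any such $Y^0$ \emph{good} for $K$.

The group $\SL(Y^0)$ additively generates the endomorphism ring of $Y^0$. Hence $K\cap(Y^0\otimes Y_2)=Y^0\otimes\Phi(K)$ for a subspace $\Phi(K)\le Y_2$, of codimension $O(\varepsilon m)$. For good $w$,
\begin{equation}\label{eq.good}
w\otimes\varphi\in K\iff\varphi\in\Phi(K).
\end{equation}
Moreover, $\varphi\in\Phi(K)$ if and only if $\{w\in Y_1:w\otimes\varphi\in K\}$ has rank greater than $\frac12\rk Y_1$. So $\Phi(K)$ is independent of $Y^0$ and uniformly definable. It is equivariant under $L_2$ and invariant under $L_1$, and $\Phi(K\cap K')=\Phi(K)\cap\Phi(K')$. Exchanging the two factors defines $\Psi(K)\le Y_1$.

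For $x\in X$, put $\Phi_x=\Phi(L_x)$ and $\Psi_x=\Psi(L_x)$. Call a subgroup $B\le G$ \emph{local} if it lies in the group generated by two conjugates of $D$. By Proposition~\ref{prop.small}, $\Phi_B=\Phi(C_L(B))$ is then defined. For $h\in B$ we have $C_L(B)\cap L_x=C_L(B)\cap L_{hx}$, so
\begin{equation}\label{eq.cap}
\Phi_B\cap\Phi_x=\Phi_B\cap\Phi_{hx}.
\end{equation}
For generic $x$, the subspace $\Phi_x$ is generic in its Grassmannian, by equivariance under $L_2$. Hence $\Phi_B+\Phi_x=Y_2$.

\emph{Step 2: for generic $x$, either $\Phi_x\ne Y_2$ or $\Psi_x\ne Y_1$.} Suppose otherwise. Then $L_x$ contains $Y_1^x\otimes Y_2+Y_1\otimes Y_2^x$, where $Y_1^x=\{w:w\otimes Y_2\le L_x\}$ and $Y_2^x$ is defined symmetrically. These are generic subspaces of codimension at most a quarter of the dimension.

Let $h$ lie in a conjugate of $D$. It centralizes a subgroup $Y^0\otimes\Phi_{\langle h\rangle}$. So $\fa=\fa_x+C_\fa(h)$ for generic $x$, and likewise at $hx$. Thus $h$ maps the orbit $\fa x$ onto $\fa hx$, and it carries the permutation group induced by $\fa$ on the first orbit to the one induced on the second. By composition, the same holds for every $g\in\Gamma$.

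It follows that $[\fa,g^{-1}\fa g]$ fixes generic points, and so is trivial. The normal closure of $\fa$ in $\Gamma$ is therefore abelian, and $\fa$ lies in the Fitting subgroup of $G$. By Fact~\ref{fact.perm}, $G$ is affine and $\rk X\ge\rk\fa\ge|S_1||S_2|$. This contradicts the hypothesis.

By symmetry, assume that $E_x=Y_2/\Phi_x$ has dimension $\delta>0$ for generic $x$.

\emph{Step 3: a cocycle.} Let $B$ be local, $h\in B$, and $x$ generic. By \eqref{eq.cap} there are isomorphisms
\[E_x\cong\Phi_B/(\Phi_B\cap\Phi_x)\cong E_{hx}.\]
Their composite does not depend on $B$, since $\Phi_B\le\Phi_{\langle h\rangle}$. So $h$ acts on germs of definable sections $x\mapsto s(x)\in E_x$ at the generic point of $X$. Call this operator $\hat h$. The map $h\mapsto\hat h$ is a homomorphism on every local subgroup. Each $\varphi\in Y_2$ defines a section, which we also denote by $\varphi$.

\emph{Step 4: for a conjugate $D'$ of $D$, the sections $\hat h\varphi$ with $h\in D'$ and $\varphi\in Y_2$ span a space of dimension at most $\rho$.} Put $K=C_L(D')$, and fix a subspace $Y^0$ for $K$ as in Step~1 and a nonzero $w\in Y^0$. Let $x_0$ be generic. Some vector of $Y^0$ is good for $K_{x_0}$. Move it to $w$ by an element $l\in K\cap L_1$, and put $x=lx_0$. Then $w$ is good for $K_x$. So for every $h\in D'$ it is good for $L_{h^{-1}x}$, and $\Phi_{h^{-1}x}=\Phi_{h^{-1}x_0}$.

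Given $h$ and $\varphi$, over which $x_0$ is generic, write $\varphi=\varphi'+\varphi''$ with $\varphi'\in\Phi_{D'}$ and $\varphi''\in\Phi_{h^{-1}x_0}$. By \eqref{eq.good}, $w\otimes\varphi''$ fixes $h^{-1}x$, and $w\otimes\varphi'$ commutes with $h$. Hence
\[h(w\otimes\varphi)h^{-1}\cdot x=(w\otimes\varphi')\cdot x ,\]
and the class of $\varphi'$ in $E_{x_0}$ is $(\hat h\varphi)(x_0)$.

The group $w\otimes\Phi_{D'}$ commutes with all the elements $h(w\otimes\varphi)h^{-1}$. So for $\xi_1,\dots,\xi_r\in F$, the product
\[q(\xi)=\prod_{i=1}^rh_i(w\otimes\xi_i\varphi_i)h_i^{-1}\]
moves $x$ to $(w\otimes\psi)x$, where $\psi$ represents $\sum_i\xi_i(\hat h_i\varphi_i)(x_0)$. By \eqref{eq.good}, the point $(w\otimes\psi)x$ determines $\psi$ modulo $\Phi_{x_0}$. If the sections $\hat h_i\varphi_i$ are linearly independent, then $q\colon F^r\to G$ is definable and injective. Thus $r\le\rho$.

\emph{Step 5: a projective representation.} Pass to the line bundle $\bigwedge^\delta E_x$. Let $\tilde\Gamma$ be the group of germs of bundle automorphisms generated by the $\hat h$, with $h$ in a conjugate of $D$. It maps onto $\Gamma$. Two such elements $h,h'$ lie in a local subgroup, so
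\begin{equation}\label{eq.conj}
\hat h\,\hat h'\,\hat h^{-1}=\widehat{hh'h^{-1}} .
\end{equation}
Hence the kernel of $\tilde\Gamma\to\Gamma$ is central. Its elements are multiplications by $\Gamma$-invariant germs of functions. As $\Gamma$ is transitive, they are scalars.

Let $\cM_0$ be the space of sections coming from $\bigwedge^\delta Y_2$, and let $\cM$ be the $\tilde\Gamma$-module it generates. Call a section \emph{finite} if it generates a finite-dimensional module under each conjugate of $D$. The sections in $\cM_0$ are finite by Step~4. By \eqref{eq.conj}, the finite sections form a $\tilde\Gamma$-invariant subspace, which therefore contains $\cM$.

By Zilber's indecomposability theorem, $\Gamma=D_1\cdots D_r$ for finitely many conjugates $D_i$ of $D$. So $\cM$ is spanned by $\hat D_1\cdots\hat D_r\cM_0$, and it is finite-dimensional. Each $D_i$ acts definably on $\cM$, and we obtain a definable homomorphism $\Gamma\to\pgl(\cM)$.

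Its kernel preserves the ratio of any two sections in $\cM_0$. These sections are Pl\"ucker coordinates of the generic subspace $\Phi_x$, so some ratio is nonconstant. The kernel is therefore intransitive. The intersection of its $G$-conjugates is trivial by Fact~\ref{fact.perm}, and it is a finite intersection. Thus $\Gamma$ embeds definably in a finite product of copies of $\pgl(\cM)$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm.C}]
By \cite{ABC08} we may assume that $G$ has odd type. For $\varepsilon_0$ small, Lemma~\ref{lem.component} places us in the Setup, with $m$ close to $k/16$. Take a proper connected definable subgroup of maximal rank containing $C(Z_{ab})$. Its normalizer $K$ is a maximal definable subgroup. By Proposition~\ref{prop.small}, the $L$-orbits on $G/K$ have small rank. So $G=\Gamma$ is definably linear by Proposition~\ref{prop.linear}, and it is algebraic by Corollary~\ref{cor.lin}.
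\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.A}]
Let $t\ge k$ be the degree of generic transitivity, so $n\le(t/C)^{3/2}$. By \eqref{eq.BC}, $\rk G/t^3$ is as small as we wish when $C$ is large. The setwise stabilizer of a generic $t$-tuple maps onto $\sym(t)$. In the affine case write $G=V\rtimes H$.

\emph{Reduction.} We claim that either $G$ is simple algebraic, or $G$ is affine and $H$ has a normal quasisimple algebraic subgroup $H_1$ whose Lie rank is at least a fixed positive multiple of $t$.

Suppose first that $G$ has odd type. Lemma~\ref{lem.component} places us in the Setup, with $m$ close to $t/16$, and $n$ is small. By Proposition~\ref{prop.linear} and Corollary~\ref{cor.lin}, $\Gamma/\sigma(\Gamma)$ is a product of simple algebraic groups. One of them involves $L/\sigma(L)$, and so has Lie rank at least $|R|-1$. If $G$ is not affine, then $\sigma(\Gamma)=1$, and $G$ has a normal simple algebraic subgroup. If $G$ is affine, then $\sigma(H)^\circ$ acts by scalars, by Fact~\ref{fact.schur}. So $\Gamma/V$ is a perfect central extension of that product, and Fact~\ref{fact.alg}(2) provides $H_1$.

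Suppose next that $G$ has an infinite elementary abelian $2$-subgroup. If $G$ is not affine, Fact~\ref{fact.alg}(1) gives a normal simple algebraic subgroup. If $G$ is affine, then $V$ is a $2$-group, since otherwise a $2$-unipotent subgroup of $H$ would act trivially on it. Apply Fact~\ref{fact.alg}(1) to $H$. The factor of odd type has no involutions, because a $2$-torus acts trivially on $V$. Now $G$ has a $2$-element of order greater than $t/2$. So some algebraic factor $H_1$ has a unipotent element of order greater than $t/4$, and its Lie rank is as claimed.

Finally, if $S$ is a normal simple algebraic subgroup of $G$, then $G=S\times C(S)$ by Fact~\ref{fact.alg}(2). If $C(S)\ne1$, both factors are regular and $\rk G=2n$, contrary to \eqref{eq.BC}. This proves the claim.

\emph{The simple case.} A point stabilizer has corank $n\le\rk G/t$, so it contains nontrivial unipotent elements. By Lemma~\ref{lem.dense} it is not dense. Hence it is a maximal closed subgroup. Since $t>6$, Fact~\ref{fact.big}(1) shows that $G$ is classical and the stabilizer is a subspace subgroup. If $G$ has type $A$, we are in case (1).

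Otherwise $G$ preserves a form on its natural module $F^N$. Suppose that $X$ consists of $s$-dimensional subspaces, with $s\le N/2$. Then $\dim X\ge sN/8$ and $t\dim X\le N^2$, so $N\ge10s$. Consider four members of $X$ equipped with bases. By Witt's theorem, the six $s\times s$ matrices of pairings between them take arbitrary values. A dense orbit on $X^4$ would give a dense orbit of $\gl_s(F)^4$ on a space of dimension $6s^2$, which is impossible.

In the remaining case $G$ is symplectic in characteristic $2$, and $X$ consists of the quadratic forms that polarize to the symplectic form. Two of them differ by $\langle v,\cdot\rangle^2$ for a unique vector $v$. So three of them have a nonconstant invariant $\langle v,v'\rangle$, and this case is impossible too.

\emph{The affine case.} By Fact~\ref{fact.alg}(2), $H=H_1C_H(H_1)$. So $V$ is a direct sum of definably isomorphic copies of an irreducible $H_1$-module $Y$. By Fact~\ref{fact.alg}(3), $Y$ is linear over a field $F$. Its dimension is at most $n$, which is much smaller than $t^2$. By Corollary~\ref{cor.lin}, $H_1$ is a classical group on its natural module $Y$. The definable endomorphisms of $Y$ commuting with $H_1$ are the scalars. Hence $V=Y\otimes Y'$ and $C_H(H_1)\le\gl(Y')$.

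Put $s=\dim Y'$. As $s\dim Y\le n$, we have $\dim Y\ge10s$. If $H_1$ preserved a form, three vectors of $V$ would have three pairings in $Y'\otimes Y'$, taking arbitrary values. Since $H$ is generically $3$-transitive on $V$, the group $\gl(Y')$ would have a dense orbit on a space of dimension $3s^2$. So $H_1=\SL(Y)$, and we are in case (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.B}]
We may assume that $C\ge4$. By \eqref{eq.BC}, the degree of generic transitivity exceeds $Cn^{2/3}$, so Theorem~\ref{thm.A} applies. Let $r=\rk F$.

In case (1), $n=rs(N-s)$ and $\rk G<rN^2$. In case (2), put $s=\dim Y'$; then $n=rs\dim Y$ and $\rk G\le n+r(\dim Y)^2+rs^2$. In both cases $rs^2\le n$, and
\[\rk G\le\frac{n^2}{rs^2}+3n .\]
The hypothesis on $\rk G$ forces $r=s=1$. So $G$ is $\pgl_{n+1}(F)$ on $\mathbb P^n(F)$, or $G=F^n\rtimes H$ with $H$ connected and $\SL_n(F)\le H\le\gl_n(F)$. Since $F^\times$ has rank $1$, the group $H$ is one of these two.

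The three groups have ranks $n(n+2)$, $n(n+1)$ and $n(n+1)-1$. For large $n$ we have $n^2>\binom n2+Cn^{5/3}$, which gives the last statement.
\end{proof}

\end{document}
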